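# Global Eulerian solutions of the incompressible and shallow-water semigeostrophic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional incompressible semigeostrophic equations have global weak solutions in the physical, Eulerian variables, in any bounded convex domain, for every bounded and compactly supported initial dual density. This answers a question of Ambrosio, Colombo, De Philippis and Figalli. We prove the same result for the semigeostrophic shallow-water equations, with dry regions allowed. The solutions are renormalised, satisfy the no-flux condition, conserve energy and have absolutely continuous particle paths. The proof replaces Monge–Ampère regularity theory by an elementary fact: Laguerre cells do not overlap when each is translated by a monotone function of its seed.

## 1. Introduction

### 1.1 The equations

Let $d\ge2$, let $\Omega\subset\{|x|<R\}\subset\mathbb R^d$ be a nonempty open convex set, and let $J$ be a skew-symmetric matrix with $\|J\|\le1$. The semigeostrophic equations for a convex geopotential $P_t$ and a velocity $u_t$ are
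$$
\begin{cases}
\partial_t(\sigma\nabla P)+\operatorname{div}(\sigma\nabla P\otimes u)=\sigma J(\nabla P-x),\\
\partial_t\sigma+\operatorname{div}(\sigma u)=0,\qquad \sigma u\cdot n=0\ \text{ on }\partial\Omega .
\end{cases}\tag{1}
$$
We treat two models at once.

- **(I) Incompressible flow.** Here $\sigma=1/|\Omega|$, and we normalise $\int_\Omega P=0$. The physical case is $d=3$, $Jx=(-x_2,x_1,0)$.
- **(S) Shallow water.** Here $\sigma=P-|x|^2/2\ge0$ is the depth, and by scaling we assume $\int_\Omega\sigma=1$. The physical case is $d=2$, $Jx=(-x_2,x_1)$.

Fix one of the models. A *state* is a convex function $P:\Omega\to\mathbb R$ that satisfies the conditions of that model and $\int|\nabla P|\sigma<\infty$. Its *dual measure* and Legendre transform are
$$\rho=(\nabla P)_\#\sigma,\qquad \psi(y)=\sup_{x\in\Omega}\,(x\cdot y-P(x)).$$
We identify densities with measures. Each probability measure with finite first moment is the dual measure of exactly one state (Lemma 4). Formally, (1) implies
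$$\partial_t\rho+\operatorname{div}\big(\rho\,J(y-\nabla\psi_t)\big)=0.\tag{2}$$
A *dual solution* is a narrowly continuous curve of probability densities $(\rho_t)_{t\ge0}$ that solves (2) in distributions, with $L^\infty$ norms and first moments locally bounded in time. The difficulty is to recover an integrable velocity $u$ from it.

### 1.2 Previous results

Equation (2) was solved by Benamou and Brenier [5] for (I) and by Cullen and Gangbo [10] for (S). Cullen and Feldman [9] constructed Lagrangian flows in physical space for both models, without showing that these flows have an integrable velocity. Feldman and Tudorascu [14] constructed relaxed Lagrangian solutions for general data. For bounded dual densities, Loeper [16] bounded the time derivatives of the factors in the polar factorisation as measures.

The best global Eulerian results are due to Ambrosio, Colombo, De Philippis and Figalli, and concern (I). In [2] they treat the two-dimensional torus with $\rho_0$ bounded above and away from zero. In [3] they treat convex $\Omega\subset\mathbb R^3$, assuming
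$$\rho_0\le\Lambda(1+|y|)^{-K}\ \text{ with }K>4,\qquad\text{and}\qquad 1/\rho_0\in L^\infty_{\rm loc}(\mathbb R^3).$$
Their velocity is locally integrable, and their test functions vanish near $\partial\Omega$.

The lower bound on $\rho_0$ forces the temperature $\partial_3P_0$ to be unbounded, so it excludes all Lipschitz initial data. It is needed for the $W^{2,1}$ estimate of De Philippis and Figalli [12], which fails for degenerate densities [18]. The compactly supported case is posed in [3] as a problem that "seems to require completely new ideas and ingredients". The recent regularity results for the semigeostrophic system in [8, 19] also assume two-sided density bounds. For (S), I know of no previous global Eulerian existence theorem.

### 1.3 New results

**Theorem 1.** *In either model, let $P_0$ be a state whose dual measure has a density satisfying*
$$\rho_0(y)\le\Lambda(1+|y|)^{-K}\quad\text{for some }\Lambda<\infty,\ K>d+1.\tag{3}$$
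*Then a dual solution starting from $\rho_0$ exists. For every such dual solution, with states $P_t$, there is a Borel vector field $u$ with the following properties.*

**(a)** *For every $T<\infty$,*
$$\operatorname*{ess\,sup}_{0<t<T}\int_\Omega(1+|\nabla P_t|)\,|u_t|\,\sigma_t\,dx\le C(d,R,\Lambda,K,T).$$

**(b)** *For all $\phi\in C^1_c([0,\infty)\times\mathbb R^d)$ and all $\beta\in C^1(\mathbb R^d)$ with bounded gradient,*
$$\int_0^\infty\!\!\int_\Omega\Big[\beta(\nabla P)(\partial_t\phi+u\cdot\nabla\phi)+\phi\,\nabla\beta(\nabla P)\cdot J(\nabla P-x)\Big]\sigma\,dx\,dt+\int_\Omega\beta(\nabla P_0)\,\phi(0,\cdot)\,\sigma_0\,dx=0.$$

**(c)** *There is a flow $F_t$ with $F_0=\mathrm{id}$ and $(F_t)_\#\sigma_0=\sigma_t$. For $\sigma_0$-a.e. $x$, the path $t\mapsto F_t(x)$ is locally absolutely continuous and solves $\dot F_t=u_t(F_t)$. For every $t$ we have $\rho_t(\nabla P_t(F_t))=\rho_0(\nabla P_0)$ $\sigma_0$-a.e.*

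**(d)** *If $\rho_0$ has compact support, then $\nabla P$ is bounded on bounded time intervals, and the energy $\frac12\int_\Omega(|\nabla P_t-x|^2\sigma_t+\sigma_t^2)\,dx$ is constant.*

Taking $\beta=1$ and $\beta(y)=y_i$ in (b) gives the weak form of (1), including the initial and boundary conditions. For (I) with $d=3$, Theorem 1 therefore removes the lower bound from the existence theorem of [3], and adds integrability up to the boundary and the no-flux condition.

By the area formula, (3) holds for every Lipschitz state with $\det D^2P_0\ge c\,\sigma_0$ a.e. for some $c>0$. This includes every uniformly convex state in $C^2(\overline\Omega)$. Section 6 shows that boundedness of $\rho_0$ cannot simply be dropped.

The main step does not use the dynamics.

**Theorem 2.** *Let $(Z_t)_{0\le t\le T}$ be a jointly measurable $\mathbb R^d$-valued process on a probability space $\Xi$. Assume that the law of each $Z_t$ satisfies (3), with the same $\Lambda,K$, and that*
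$$|Z_t-Z_s|\le L(t-s)(1+|Z_s|)\quad\text{a.s., for }s<t.$$
*Let $P_t$ be the state whose dual measure is the law of $Z_t$, and put $X_t=\nabla\psi_t(Z_t)$. Then there is $V\in L^1((0,T)\times\Xi;\mathbb R^d)$ such that*
$$X_t=X_0+\int_0^tV_s\,ds\quad\text{a.s., for every }t.$$
*Moreover $\mathbb E[(1+|Z_t|)|V_t|]\le C$ for a.e. $t$, and $\|\sigma_t-\sigma_s\|_{L^2}\le C|t-s|$, where $C=C(d,R,\Lambda,K,L)$.*

In model (I), $Z_t=\nabla P_t\circ X_t$ is Brenier's polar factorisation [7]. So on a convex domain the time derivative of the measure-preserving factor has no singular part. This sharpens the measure bound of [16].

### 1.4 Method

We take from Bourne, Egan, Pelloni and Wilkinson [6], who build on Cullen and Purser [11], the idea of replacing the potential by a piecewise affine one, computing exactly on its Laguerre cells, and passing to the limit. They use it to solve the dual equation. We use it to prove a non-compression lemma (Lemma 3), which we apply twice. In dual space it shows that an explicit time step for the dynamics of [6] preserves density bounds. In physical space it yields an equi-integrability estimate (Proposition 5) that replaces $W^{2,1}$ regularity.

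Lemma 3 is related to the Jacobian bounds along displacement interpolations and generalised geodesics [17, 4], and to the rigidly breaking flows of Liu and Pego [15]. Identity (5) below is a finite-difference form of the energy estimate in [16, 2, 3].

Besides basic convex analysis and optimal transport, we use two published theorems.

**Alexandrov's theorem** [20, Theorem 14.25]. A convex function $f$ is twice differentiable at a.e. $x$, in the sense that $p=\nabla f(x)+D^2f(x)h+o(|h|)$ uniformly for $p\in\partial f(x+h)$. Throughout, $D^2f$ denotes this pointwise Hessian.

**Ambrosio's theorem** ([1]; see also [9]). Let $b$ be a bounded, divergence-free vector field in $L^1((0,T);BV_{\rm loc}(\mathbb R^d))$. It has a Borel flow, unique up to null sets, such that almost every trajectory is an integral curve of $b$ and each time-$t$ map preserves Lebesgue measure. These maps are invertible up to null sets. Every bounded weak solution of $\partial_t\rho+\operatorname{div}(b\rho)=0$ is the push-forward of its initial datum by the flow.

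## 2. Laguerre cells and states

A map $A:\mathbb R^d\to\mathbb R^d$ is *monotone* if $(A(z)-A(z'))\cdot(z-z')\ge0$ for all $z,z'$.

**Lemma 3 (sliding cells).** *Let $f$ be convex on an open convex set $O\subset\mathbb R^d$, and let $A$ be monotone. Let $E\subset O$ be a measurable set such that, for every $x\in E$, $f$ is differentiable at $x$ and $A$ is continuous at $\nabla f(x)$. Then for every Borel $\zeta\ge0$,*
$$\int_E\zeta\big(x+A(\nabla f(x))\big)\,dx\le\int_{\mathbb R^d}\zeta\,dx .$$

*Proof.* First let $f(x)=\max_{i\le n}(x\cdot z_i-c_i)$ with distinct seeds $z_i$. Let $C_i\subset O$ be the open Laguerre cell on which the $i$-th function is strictly the largest. These cells cover $O$ up to a null set. If $x\in C_i$, $x'\in C_j$ and $i\ne j$, then $(x-x')\cdot(z_i-z_j)>0$. Hence
$$\big(x+A(z_i)-x'-A(z_j)\big)\cdot(z_i-z_j)>0 .$$
So the translated cells $C_i+A(z_i)$ are pairwise disjoint. This proves the inequality, even with $O$ in place of $E$.

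In general, choose supporting affine functions of $f$ at a dense sequence of points of $O$, and let $f_n$ be the maximum of the first $n$. Then $f_n\to f$ locally uniformly, so $\nabla f_n\to\nabla f$ a.e., and $A(\nabla f_n)\to A(\nabla f)$ a.e. on $E$. Fatou's lemma gives the inequality for nonnegative $\zeta\in C_c(\mathbb R^d)$. It is therefore an inequality between Radon measures, and holds for all Borel $\zeta\ge0$. ∎

We now collect basic facts about states. The transform $\psi$ is convex and $R$-Lipschitz on $\mathbb R^d$, and $\partial\psi$ takes values in $\overline\Omega$. If $y\in\partial P(x)$, then $x\in\partial\psi(y)$ and $\psi(y)=x\cdot y-P(x)$. Consequently, if $\rho$ is absolutely continuous,
$$\nabla\psi\circ\nabla P=\mathrm{id}\ \ \sigma\text{-a.e.},\qquad\nabla P\circ\nabla\psi=\mathrm{id}\ \ \rho\text{-a.e.},\qquad(\nabla\psi)_\#\rho=\sigma.\tag{4}$$

By Poincaré's inequality, the first moment of $\rho$ controls $\|P\|_{W^{1,1}(\Omega)}$ in (I). In (S) it controls $\|\sigma^2\|_{W^{1,1}(\Omega)}$, because $\nabla(\sigma^2)=2\sigma(\nabla P-x)$ and $\sigma\le2/|\Omega|$ on at least half of $\Omega$. In particular $\int|P|\sigma'<\infty$ for any two states $P,P'$.

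Let $X,X'$ be random variables on one probability space, with laws $\sigma,\sigma'$. Put $Z=\nabla P(X)$, $Z'=\nabla P'(X')$ and
$$B=P(X')-P(X)-Z\cdot(X'-X),\qquad B'=P'(X)-P'(X')-Z'\cdot(X-X').$$
By convexity $B,B'\ge0$. In both models $\int(P-P')(\sigma-\sigma')=\|\sigma-\sigma'\|_{L^2}^2$. Adding and taking expectations gives
$$\mathbb EB+\mathbb EB'+\|\sigma-\sigma'\|_{L^2}^2=\mathbb E\big[(Z'-Z)\cdot(X'-X)\big].\tag{5}$$

The next lemma is essentially known [7, 10]. We include a proof in the form we need.

**Lemma 4.** *Each probability measure $\rho$ with finite first moment is the dual measure of a unique state. If $\rho_n\to\rho$ narrowly with bounded first moments, then $P_n\to P$ locally uniformly, $\nabla P_n\to\nabla P$ a.e., and $\sigma_n\to\sigma$ in $L^1$.*

*Proof.* *Uniqueness.* If $P,P'$ have the same dual measure, the gluing lemma provides $X,X'$ with $Z=Z'$. Then (5) gives $\sigma=\sigma'$, which settles (S). It also gives $B=0$, so $\nabla P'(X')\in\partial P(X')$ a.s., which settles (I).

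*Stability.* Let $P_n$ be states with dual measures $\rho_n$. By the $W^{1,1}$ bounds above and Rellich's theorem, a subsequence converges in $L^1(\Omega)$, and so do the corresponding $\sigma_n$. By convexity the convergence is locally uniform and the gradients converge a.e. The limit is therefore a state with dual measure $\rho$. By uniqueness, the whole sequence converges.

*Existence.* By the preceding argument it suffices to treat $\rho=\sum_{i\le n}m_i\delta_{z_i}$, with $m_i>0$ and distinct $z_i$. For (I) this is semi-discrete optimal transport [6, Section 2]. For (S), put $f_c(x)=\max_i(x\cdot z_i-c_i)$ and
$$\mathcal K(c)=\sum_i m_ic_i+\frac12\int_\Omega\big(f_c-|x|^2/2\big)_+^2\,dx .$$
With $c_-=\min_i c_i$ and $c_+=\max_i c_i$, we have
$$\mathcal K(c)\ge c_-+(\min_i m_i)(c_+-c_-)+\tfrac12|\Omega|(-c_--C)_+^2 .$$
So the $C^1$ function $\mathcal K$ is coercive and has a minimiser. There $\partial_i\mathcal K=0$ reads $\int_{C_i}(f_c-|x|^2/2)_+=m_i$. Hence $P=\max(f_c,|x|^2/2)$ is the required state. ∎

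## 3. Equi-integrability without a lower density bound

The distributional Hessian of $\psi$ may have a singular part. The following estimate shows that this part does not affect difference quotients integrated against $\rho$.

**Proposition 5.** *Let $P$ be a state with absolutely continuous dual measure $\rho$. For all $v\in\mathbb R^d\setminus\{0\}$ and $N\ge4$,*
$$\int\Big(\frac{|\nabla\psi(y+v)-\nabla\psi(y)|}{|v|}-N\Big)_+d\rho(y)\le2^{d+1}\int\big(2\|D^2\psi(y)\|-N\big)_+\,d\rho(y).\tag{6}$$

*Proof.* Since $\rho$ is absolutely continuous, there is a Borel set $\Gamma\subset\Omega$ of full $\sigma$-measure such that, for $x\in\Gamma$, $P$ is twice differentiable at $x$ and $\psi$ is twice differentiable at $\nabla P(x)$. If $p\in\partial P(x+h)$, then $x+h\in\partial\psi(p)$. Composing the two expansions gives $D^2\psi(\nabla P(x))\,D^2P(x)=I$. With $g(x)=\|D^2\psi(\nabla P(x))\|$, it follows that
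$$D^2P(x)\ge g(x)^{-1}I\qquad(x\in\Gamma).\tag{7}$$

The vector $\xi(x)=\nabla\psi(\nabla P(x)+v)-x$ is defined for $\sigma$-a.e. $x$. Let $E$ be the set of $x\in\Gamma$ at which it is defined, $\sigma(x)>0$ and $|\xi(x)|>4|v|$. By (4), and since $N\ge4$, the left side of (6) equals
$$\int_E\big(|\xi|/|v|-N\big)_+\,\sigma\,dx.$$
For $x\in E$ and $0\le\lambda<1$ put $S_\lambda x=x+\lambda\xi(x)$. This point lies in $\Omega$, because $\Omega$ is convex and $x+\xi(x)\in\overline\Omega$.

*Step 1: $P$ is almost affine along each segment.* Fix $x\in E$, and write $y=\nabla P(x)$, $\xi=\xi(x)$ and $\varphi(\lambda)=P(S_\lambda x)$. Let $0<\lambda<1$ and $p\in\partial P(S_\lambda x)$. The pairs $(y,x)$, $(p,S_\lambda x)$ and $(y+v,x+\xi)$ lie in the graph of $\partial\psi$. Monotonicity gives $(p-y)\cdot\xi\ge0$ and $(y+v-p)\cdot\xi\ge0$. The right derivative $\varphi'(\lambda)$ equals $p\cdot\xi$ for some such $p$, so
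$$y\cdot\xi\le\varphi'(\lambda)\le(y+v)\cdot\xi .\tag{8}$$

*Step 2: the segment stays in the fluid.* We claim that
$$\sigma(S_\lambda x)\ge\tfrac12\sigma(x)\qquad(x\in E,\ 0\le\lambda\le\tfrac12).\tag{9}$$
This is trivial in (I). In (S), (8) and $P\ge|\cdot|^2/2$ give
$$\varphi(\lambda)\ge\varphi(0)+\lambda\,y\cdot\xi,\qquad\tfrac12|x+\xi|^2\le\varphi(1^-)\le\varphi(0)+(y+v)\cdot\xi .$$
Eliminating $y\cdot\xi$, we get $\varphi(\lambda)\ge(1-\lambda)P(x)+\frac\lambda2|x+\xi|^2-\lambda\,v\cdot\xi$. Subtracting $|S_\lambda x|^2/2$ yields
$$\sigma(S_\lambda x)\ge(1-\lambda)\sigma(x)+\lambda\Big(\frac{1-\lambda}2|\xi|^2-v\cdot\xi\Big).$$
The last bracket is nonnegative because $\lambda\le\frac12$ and $|\xi|>4|v|$. This proves (9).

*Step 3: the segments do not concentrate.* Let $a$ be any selection of $\partial\psi$. It is monotone, and it is continuous wherever $\psi$ is differentiable. On $E$ we have
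$$S_\lambda x=(1-\lambda)\big(x+A(\nabla P(x))\big),\qquad A(y)=\frac{\lambda}{1-\lambda}\,a(y+v).$$
Lemma 3 gives $\int_E\zeta(S_\lambda x)\,dx\le(1-\lambda)^{-d}\int\zeta$. We apply this to $\zeta\sigma$, extended by zero, and use (9). For every Borel $\zeta\ge0$ and $0\le\lambda\le\frac12$ we obtain
$$\int_E\zeta(S_\lambda x)\,\sigma(x)\,dx\le2^{d+1}\int_\Omega\zeta\,\sigma\,dx .\tag{10}$$

*Step 4: conclusion.* By (10) with $\zeta=\mathbf 1_{\Omega\setminus\Gamma}$ and Fubini's theorem, for $\sigma$-a.e. $x\in E$ we have $S_\lambda x\in\Gamma$ for a.e. $\lambda\in(0,\frac12)$. At such $\lambda$, the nondecreasing function $\varphi'$ has derivative $\xi\cdot D^2P(S_\lambda x)\xi$. The integral of the derivative of a nondecreasing function is at most its increment. So (7) and (8) give
$$|\xi|^2\int_0^{1/2}\frac{d\lambda}{g(S_\lambda x)}\le v\cdot\xi\le|v||\xi| .$$
By Cauchy–Schwarz, $\frac14\le\int_0^{1/2}g(S_\lambda x)\,d\lambda\,\int_0^{1/2}g(S_\lambda x)^{-1}d\lambda$. Therefore
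$$\frac{|\xi|}{|v|}\le2\int_0^{1/2}2g(S_\lambda x)\,d\lambda .$$
The right side is an average over $\lambda$, so Jensen's inequality gives
$$\Big(\frac{|\xi|}{|v|}-N\Big)_+\le2\int_0^{1/2}\big(2g(S_\lambda x)-N\big)_+\,d\lambda .$$
Integrating over $E$ against $\sigma$ and using (10) proves (6). ∎

## 4. Proof of Theorem 2

We may assume $L>0$. Constants $C$ depend only on $d,R,\Lambda,K,L$. By Lemma 4, $P_t(x)$ is jointly continuous, so $\nabla\psi_t(y)$ and $X_t$ are jointly measurable.

For $k\ge1$ let $Q_k=\{2^{k-1}\le1+|y|<2^k\}$, and put $w=2^k$ on $Q_k$. Thus $1+|y|\le w(y)\le2(1+|y|)$. In Steps 1–3 we fix $t<T$ and drop it from the notation, writing $\rho$ for the law of $Z=Z_t$.

*Step 1: spatial increments.* For $r>0$ define, almost everywhere,
$$\omega_r(y)=\sum_{j=1}^d\big(\partial_j\psi(y+re_j)-\partial_j\psi(y-re_j)\big),\qquad H_r(y)=\frac{w(y)}{r}\,\omega_{rw(y)}(y).$$
On a line parallel to $e_j$, the function $\partial_j\psi$ is nondecreasing with values in $[-R,R]$. So the $j$-th term of $\omega_r$ is nonnegative and has integral at most $4Rr$ on that line. Since $Q_k\subset[-2^k,2^k]^d$, Fubini's theorem and (3) give
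$$\int_{Q_k}\frac{\omega_r}r\,d\rho\le C\,2^{(d-1-K)k},\qquad\int_{Q_k}H_r\,d\rho\le C\,2^{(d+1-K)k}.\tag{11}$$
Both bounds are summable in $k$.

Along any sequence $r\to0$ we have $\omega_r/r\to2\operatorname{tr}D^2\psi$ a.e. By Fatou's lemma, $\|D^2\psi\|\in L^1(\rho)$. The right side of (6) therefore tends to zero as $N\to\infty$. Since $\omega_r/r$ is bounded by a sum of $2d$ difference quotients of the kind in (6), the family $\{\omega_r/r\}_{r>0}$ is uniformly integrable with respect to $\rho$.

It follows that $\{H_r\}$ is uniformly integrable on each $Q_k$, and (11) controls the large shells uniformly in $r$. Hence
$$\sup_{r>0}\int H_r\,d\rho\le C,\qquad\lim_{N\to\infty}\ \sup_{r>0}\int(H_r-N)_+\,d\rho=0.\tag{12}$$

*Step 2: a pointwise bound for time increments.* Let $0<h\le T-t$, and let primes denote objects at time $t+h$. By (4) we are in the setting of (5). For any fixed $v$, Young's inequality and the convexity of $\psi$ give, almost surely,
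$$B=P(X')+\psi(Z)-X'\cdot Z\ \ge\ X'\cdot v+\psi(Z)-\psi(Z+v)\ \ge\ v\cdot\big(X'-\nabla\psi(Z+v)\big).$$
Taking $v=\pm re_j$, we find
$$\partial_j\psi(Z-re_j)-\frac Br\le X'\cdot e_j\le\partial_j\psi(Z+re_j)+\frac Br .$$
Also $X\cdot e_j=\partial_j\psi(Z)$ lies between the two values $\partial_j\psi(Z\pm re_j)$. Summing over $j$ gives
$$|X'-X|\le\frac{d}{r}\,B+\omega_r(Z).$$
Let $M>0$, and use this with $r=Mh2^k$ on the event $\{Z\in Q_k\}$. Writing $Y_h=w(Z)|X'-X|/h$, we obtain
$$Y_h\le\frac{d}{Mh^2}\,B+M\,H_{Mh}(Z).\tag{13}$$

*Step 3: uniform integrability at a fixed time.* The expectation $\mathbb EY_h$ is finite, because $|X'-X|\le2R$ and $Z$ is integrable. By (5) and the hypothesis on $Z$,
$$\mathbb EB+\|\sigma'-\sigma\|_{L^2}^2\le Lh^2\,\mathbb EY_h .$$
Taking $M=2dL$ in (13) and using (12) gives $\mathbb EY_h\le\frac12\mathbb EY_h+C$. Therefore
$$\mathbb EY_h\le C,\qquad\mathbb EB\le Ch^2,\qquad\|\sigma'-\sigma\|_{L^2}\le Ch.\tag{14}$$
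Now we use (13) again, with arbitrary $M$:
$$\sup_h\mathbb E(Y_h-N)_+\le\frac CM+\sup_{r>0}\int(MH_r-N)_+\,d\rho .$$
Letting first $N\to\infty$ and then $M\to\infty$, we conclude from (12) that
$$\lim_{N\to\infty}\ \sup_h\mathbb E(Y_h-N)_+=0.\tag{15}$$

*Step 4: the velocity.* Put $V^n_t=n(X_{t+1/n}-X_t)$ for $t\le T-1/n$, and $V_t^n=0$ otherwise. The functions
$$t\mapsto\sup_n\mathbb E\big(|V^n_t|-N\big)_+$$
are measurable. They are bounded by $C$ by (14), and tend to zero pointwise as $N\to\infty$ by (15). By dominated convergence, $(V^n)$ is uniformly integrable on $(0,T)\times\Xi$. No uniformity of (15) in $t$ is needed.

By the Dunford–Pettis theorem, a subsequence converges weakly in $L^1$ to some $V$. For every interval $I\subset(0,T)$, weak lower semicontinuity and (14) give $\int_I\mathbb E[w(Z_t)|V_t|]\,dt\le C|I|$. This is the stated bound on $V$.

Finally, $t\mapsto X_t$ is Lipschitz into $L^1(\Xi)$ by (14). So for $t<T$ and large $n$,
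$$\int_0^tV^n_s\,ds=n\int_t^{t+1/n}X_s\,ds-n\int_0^{1/n}X_s\,ds\ \longrightarrow\ X_t-X_0\quad\text{in }L^1(\Xi).$$
Hence $X_t-X_0=\int_0^tV_s\,ds$. The case $t=T$ follows by continuity. ∎

## 5. Proof of Theorem 1

### 5.1 A dual solution

Fix $\tau\in(0,1]$. Starting from $\rho^0=\rho_0$, let $P^n$ be the state with dual measure $\rho^n$, and define
$$\rho^{n+1}=(\Phi^n)_\#\rho^n,\qquad\Phi^n(y)=e^{\tau J}\big(y-\tau J\nabla\psi^n(y)\big).\tag{16}$$
The linear map $A=-\tau J$ is monotone because $J$ is skew-symmetric, and $e^{\tau J}$ is a rotation. Lemma 3 with $f=\psi^n$ and $O=\mathbb R^d$ therefore gives
$$\|\rho^{n+1}\|_\infty\le\|\rho^n\|_\infty\le\Lambda .$$
Moreover,
$$\big||\Phi^n(y)|-|y|\big|\le\tau R,\qquad\Phi^n(y)=y+\tau J(y-\nabla\psi^n(y))+O\big(\tau^2(1+|y|)\big).$$
So for $n\tau\le T$ the first moments are bounded, and consecutive measures are at 1-Wasserstein distance at most $C_T\tau$. By tightness and the Arzelà–Ascoli argument, along a sequence $\tau\to0$ we have $\rho^{\lfloor t/\tau\rfloor}\to\rho_t$ narrowly for every $t\ge0$. The limit is narrowly continuous, is bounded by $\Lambda$, and has locally bounded first moments.

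For $\zeta\in C_c^\infty(\mathbb R^d)$, Taylor's formula gives
$$\int\zeta\,d\rho^{n+1}-\int\zeta\,d\rho^n=\tau\int_\Omega\nabla\zeta(\nabla P^n)\cdot J(\nabla P^n-x)\,\sigma^n\,dx+O(\tau^2),$$
uniformly in $n$. We sum over $n$ and pass to the limit by Lemma 4 and dominated convergence. By (4), the result is the weak form of (2).

*Remark.* The scheme (16) is the many-particle limit of
$$z_i\mapsto e^{\tau J}(z_i-\tau J\bar x_i),$$
where $\bar x_i$ is the $\sigma$-centroid of the Laguerre cell of $z_i$. This is a splitting step for the system $\dot z_i=J(z_i-\bar x_i)$ of [6]. Indeed, let finitely supported measures with states $\tilde P_m$ converge narrowly to $\rho^n$, with bounded first moments. Realise them as the laws of random seeds $z_m\to z$ a.s. The centroid attached to $z_m$ minimises $\tilde P_m(x)-z_m\cdot x$. Almost surely $P^n(x)-z\cdot x$ has the unique minimiser $\nabla\psi^n(z)\in\Omega$. By Lemma 4 and convexity, the centroids converge to it.

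### 5.2 The physical flow

Now let $(\rho_t)$ be any dual solution starting from $\rho_0$. The rotated density $\rho_t\circ e^{tJ}$ solves the continuity equation with field
$$b_t=-J\nabla(\psi_t\circ e^{tJ}).$$
This field is divergence-free and bounded by $R$. It is locally $BV$ uniformly in $t$, since $\psi_t$ is convex and $R$-Lipschitz. Let $\tilde G_t$ be its flow, given by Ambrosio's theorem, and put $G_t=e^{tJ}\tilde G_t$. Then $G_t$ preserves Lebesgue measure and is invertible up to null sets. Almost everywhere,
$$\dot G_t=J\big(G_t-\nabla\psi_t(G_t)\big),\qquad\rho_t\circ G_t=\rho_0,\qquad\big||G_t(y)|-|y|\big|\le Rt.\tag{17}$$
In particular $\rho_t(y)\le\Lambda(1+Rt)^K(1+|y|)^{-K}$.

On the probability space $(\Omega,\sigma_0)$, the process $Z_t=G_t\circ\nabla P_0$ has law $\rho_t$. By (17) it satisfies the hypotheses of Theorem 2 on each $[0,T]$, with $L=1+R(1+T)$. The velocities $V$ obtained for different $T$ agree a.e. where both are defined. By (4), $X_0=\mathrm{id}$. Define
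$$F_t(x)=x+\int_0^tV_s(x)\,ds .$$
Almost every path is locally absolutely continuous, and for each $t$,
$$F_t=\nabla\psi_t\circ G_t\circ\nabla P_0\qquad\sigma_0\text{-a.e.}$$
Thus $F$ is a version of the Cullen–Feldman flow. By (4), $(F_t)_\#\sigma_0=\sigma_t$, $Z_t=\nabla P_t(F_t)$, and $F_t$ is invertible up to null sets.

The map $(t,x)\mapsto(t,F_t(x))$ pushes $\sigma_0\,dx\,dt$ to $\sigma_t\,dx\,dt$. It therefore pushes $V\sigma_0\,dx\,dt$ to a measure of the form $u\,\sigma_t\,dx\,dt$ with $u$ Borel. For a.e. $t$ we have $u_t\sigma_t=(F_t)_\#(V_t\sigma_0)$, and invertibility gives $u_t\circ F_t=V_t$. Together with (17) and the bound of Theorem 2, this proves (a) and (c).

### 5.3 The Eulerian equations

For $\sigma_0$-a.e. $x$, both $F_t(x)$ and $Z_t(x)$ are locally absolutely continuous, with $\dot F=u_t(F)$ and $\dot Z=J(Z-F)$ for a.e. $t$. For $\phi,\beta$ as in (b), the chain rule gives
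$$\frac d{dt}\big[\phi(t,F_t)\beta(Z_t)\big]=\beta(Z_t)\,(\partial_t\phi+u\cdot\nabla\phi)(t,F_t)+\phi(t,F_t)\,\nabla\beta(Z_t)\cdot J(Z_t-F_t).$$
Since $|\beta(y)|\le C(1+|y|)$, the right side is integrable against $\sigma_0\,dx\,dt$ by (a) and the moment bound. Integrating, and using $Z_t=\nabla P_t(F_t)$ and $(F_t)_\#\sigma_0=\sigma_t$, gives (b).

### 5.4 Energy

Suppose $\rho_0$ is supported in $\{|y|\le R_0\}$. By (17), $|\nabla P_t|\le R_0+Rt$ a.e. on $\{\sigma_t>0\}$. In (S), $\nabla P_t=x$ a.e. on $\{\sigma_t=0\}$. So $\nabla P$ is bounded on bounded time intervals, and $p_t=P_t-|x|^2/2$ is Lipschitz.

By Theorem 2, $t\mapsto\sigma_t$ is locally Lipschitz into $L^2(\Omega)$, hence differentiable a.e. By (b) with $\beta=1$, for a.e. $t$,
$$\int_\Omega\chi\,\partial_t\sigma=\int_\Omega\nabla\chi\cdot u_t\,\sigma_t\qquad\text{for all }\chi\in C^1(\mathbb R^d).$$
Since $u_t\sigma_t\in L^1$, mollification extends this to Lipschitz $\chi$, and in particular to $\chi=p_t$. Using the skew-symmetry of $J$, we get
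$$\frac d{dt}\,\frac12\int|Z_t-F_t|^2\sigma_0=-\int\nabla p_t\cdot u_t\,\sigma_t=-\int p_t\,\partial_t\sigma=-\frac d{dt}\,\frac12\int\sigma_t^2 .$$
The last equality holds because $\partial_t\sigma=0$ in (I) and $p=\sigma$ in (S). Both differentiated quantities are locally absolutely continuous in $t$, and $\int|Z_t-F_t|^2\sigma_0=\int|\nabla P_t-x|^2\sigma_t$. This proves (d). ∎

## 6. A hypothesis on the dual measure is needed

In this section we take model (I) with $d=3$ and $Jx=(-x_2,x_1,0)$.

Theorem 1 cannot extend to all Lipschitz convex data. Let $\Omega$ be a ball centred at the origin and $P_0=0$. Suppose that (b) holds, with $\nabla P$ bounded and $u$ integrable on bounded time intervals. Take $\phi$ independent of $x$ on $\Omega$, and $\beta(y)=|y|^2$ on the range of $\nabla P$. Then
$$\frac d{dt}\int_\Omega|\nabla P|^2=-2\int_\Omega\nabla P\cdot Jx=0,$$
because $Jx$ is divergence-free and tangent to $\partial\Omega$. So $\nabla P=0$ a.e. The choice $\beta(y)=y_i$ then gives $Jx=0$ on $\Omega$, which is false. A similar obstruction for point masses appears in [13].

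The passage from dual to Eulerian solutions also fails for unbounded densities.

**Proposition 6.** *For every $1<q<2$ there are a bounded convex $\Omega\subset\mathbb R^3$ and a Lipschitz state $P$ with the following properties. Its dual density lies in $L^q$ and is a stationary solution of (2). No $u\in L^1_{\rm loc}$ makes $(P,u)$ a distributional solution of (1), even in the interior.*

*Proof.* Write $x=(x_h,x_3)$ and $\ell=1-|x_h|^2/2$, and let $\Omega=\{|x_3|<\ell\}$. Choose $a>1$ with $(3a-2)(q-1)<1$, and put $a'=a/(a-1)$. Up to an additive constant, let
$$P(x)=\frac{|x_3|^a}{a\,\ell^{a-1}}=\sup_{\theta\in\mathbb R}\Big(\theta x_3-\frac{|\theta|^{a'}}{a'}\,\ell\Big).$$
This is convex because $\ell$ is concave. With $s=x_3/\ell\in(-1,1)$ and $\eta=|s|^a/a'$, for $x_3\ne0$ we have
$$\nabla P=\big(\eta\,x_h,\ |s|^{a-2}s\big),\qquad\det D^2P=\frac{a-1}{(a')^2}\,\frac{|s|^{3a-2}}{\ell}.$$
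So $\nabla P$ is bounded, and it is injective on $\{x_3\ne0\}$. By the choice of $a$,
$$\int\rho^q=|\Omega|^{-q}\int_\Omega(\det D^2P)^{1-q}<\infty.$$
Since $\eta=|y_3|^{a'}/a'$ at $y=\nabla P(x)$, the flux in (2) is $\rho\,(1-a'|y_3|^{-a'})Jy$. It is integrable, axisymmetric and tangent to horizontal circles, so it is divergence-free. Thus $\rho$ is stationary.

On $\{x_3\ne0\}$ the function $P$ is smooth with invertible Hessian, and (1) reduces to
$$D^2P\,u=J(\nabla P-x)=(\eta-1)Jx.$$
By axisymmetry, $D^2P\,Jx=J\nabla P=\eta Jx$. Hence $u=(1-a'|s|^{-a})Jx$. Since $a>1$, this is not locally integrable near $\{x_3=0\}$. ∎

We do not address uniqueness, nor the case of unbounded $\rho_0\in L^q$ with $2\le q<\infty$.
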